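# Disordered vortex matter at weak drive: a rigorous bound on the current-voltage characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the driven steady state of the discretized elastic line model for vortices in a type-II superconductor with random point pins. For $N$ repelling lines at areal density $n$ and driving force $F$, we prove that the velocity, divided by its free flux-flow value, is at most $C[n^\gamma+(N^2/\ln(1/F))^\gamma]$ with $\gamma>0$. The bound holds at every positive temperature, for arbitrarily weak pinning, and uniformly as the lines become infinitely long. Finitely many such lines in an unbounded sample therefore have zero linear mobility. At a small magnetic field $B$ the linear resistivity is $O(B^{1+\gamma})$, uniformly in the cross section, so the Bardeen-Stephen law fails.

## 1. Introduction

Driven elastic objects in random media are commonly described by Langevin equations. For flux lines in a superconductor, a basic question is whether a small current produces a proportional voltage [1]. At positive temperature a line can escape from every pin, so the answer depends on collective effects at long distances.

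Assi, Chaturvedi, Dobramysl, Pleimling and Täuber [2] simulated 16 interacting lines of 100 layers. They observed almost no motion below a depinning threshold and identified this regime as superconducting. Other simulations have characterized the depinning transition [3] and the length scales of creep [4]. Scaling arguments and the functional renormalization group predict the creep law $\ln v\sim-F^{-\mu}$ [5], but neither approach is a proof.

The rigorous dynamical results known to us concern a single displacement component. They include pinning at zero temperature [6] and the equilibration of an undriven polymer [7]. Both rely on the ordering of configurations, or no-passing rule [8], which is lost for a vortex with two transverse components.

In this paper we prove a bound on the current-voltage curve for the model of Ref. [2], with the regularizations stated in section 3.1. We keep both components, the repulsion and the thermal noise. The length of the lines may be sent to infinity before the force is sent to zero, so linear response theory is not assumed.

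Several ideas come from earlier work. Deducing local equilibrium from entropy production goes back to Guo, Papanicolaou and Varadhan [9]. Our starting inequality is related to Green-Kubo formulas for interface mobilities and to entropic bounds on currents [10]. The quadratic statistic in Lemma 3 is adapted from Lacoin's proof of very strong disorder in $1+2$ dimensions [11]. Equilibrium localization theorems [12] exploit the fact that a delocalized polymer sees an annealed environment. The additional task here is to prove localization in a driven, interacting state whose distribution is unknown, and to convert it into a velocity bound.

Section 2 collects general facts about Langevin steady states and entropy. Section 3 introduces the model and the quantities we use. The bound is stated and proved in section 4, and section 5 discusses its scope.

## 2. Langevin dynamics

### 2.1 Driven steady states

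Set the friction coefficient and $k_BT$ to one, and consider

$$\dot{\mathbf r}_a=-\partial_aH+F\mathbf e+\mathbf f_a(t).\tag{1}$$

Here $\partial_a=\partial/\partial\mathbf r_a$, $\mathbf e$ is the unit vector along $x$, and the noise components are independent with covariance $2\delta(t-t')$.

In our application the configuration space is a torus times a Euclidean space, and the drift is a confining linear term plus a smooth bounded one. There is then a unique stationary density $\nu$. It is smooth and positive, with finite moments and finite Fisher information, which justifies the integrations by parts below [13].

Define $\mathbf w_a=F\mathbf e-\partial_a(H+\ln\nu)$, whose average is the mean velocity of particle $a$. Stationarity gives

$$\sum_a\langle\mathbf w_a\cdot\partial_ag\rangle=0,\qquad \sum_a\langle|\mathbf w_a|^2\rangle=F\sum_a\langle\mathbf e\cdot\mathbf w_a\rangle.\tag{2}$$

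The first identity holds for single-valued functions $g$. The second is the case $g=H+\ln\nu$.

### 2.2 Relative entropy

Write $\mathrm{KL}(Q|P)=E_Q\ln(dQ/dP)$, and let $\mathcal L(X|Y)$ denote a conditional law. We use the following standard facts [14].

Relative entropy obeys the chain rule and is superadditive when $P$ is a product. Its conditional average decreases if we drop conditioning variables on which the reference measure does not depend. The entropy inequality and Pinsker's inequality read

$$E_QX\le\mathrm{KL}(Q|P)+\ln E_Pe^X,\qquad |E_QX-E_PX|\le\sup|X|\sqrt{2\,\mathrm{KL}(Q|P)}.\tag{3}$$

In particular, if $Y\in\mathbb R^2$ is a centered Gaussian under $P$, with variance $\sigma^2$ per component, then

$$E_Q|Y|^2\le4\sigma^2[1+\mathrm{KL}(Q|P)].\tag{4}$$

Finally, let $P$ be a product, and suppose that changing coordinate $i$ changes $X$ by at most $d_i$. With $\Sigma^2=\sum d_i^2$, one has $\ln E_Pe^{t(X-E_PX)}\le t^2\Sigma^2/8$. Hence

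$$P(X-E_PX\ge t)\le e^{-2t^2/\Sigma^2},\qquad E_Q|X-E_PX|\le\Sigma\sqrt{1+\mathrm{KL}(Q|P)}.\tag{5}$$

## 3. Langevin description of interacting vortex matter

### 3.1 Elastic line model

Line $i=1,\dots,N$ has one element $\mathbf r_{i,z}\in\mathbb R^2$ in each of $L$ layers, with $\mathbf r_{i,z+L}=\mathbf r_{i,z}$. We choose the unit of length so that the spring constant is one:

$$H=\sum_{i,z}\Big[\tfrac12|\mathbf r_{i,z+1}-\mathbf r_{i,z}|^2+V_z(\mathbf r_{i,z})\Big]+\sum_z\sum_{i<i'}U(\mathbf r_{i,z}-\mathbf r_{i',z}).$$

The potentials have period $W$ in both transverse directions, so that $n=N/W^2$. Configurations that differ by translating a whole line through a period are identified. The dynamics is (1).

The repulsion $U\ge0$ is smooth and even. The pins $\omega=\{\mathbf R_{z\alpha}\}$ form independent Poisson processes of fixed positive intensity in the layers. Their law, on any set of layers, is denoted by $P$. The pinning potential is

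$$V_z(\mathbf r)=-\Phi\Big(\sum_\alpha u(\mathbf r-\mathbf R_{z\alpha})\Big),$$

where $u\ge0$ is smooth and not identically zero. Both $u$ and $U$ have range at most $b$. The function $\Phi$ is smooth, nondecreasing and bounded, and $\Phi(t)=t$ up to an arbitrarily high level. Fix $A\ge1$ such that $-A\le V_z\le0$.

Compared with Ref. [2], we have smoothed the truncated Bessel repulsion at its core and cutoff, truncated the tails of the wells, and let the depth of many overlapping wells saturate.

Below, $C$ and $c$ are positive constants that may change from line to line. They depend on the potentials and the pin intensity, and thus on temperature, but never on $N,W,L$ or $F$.

### 3.2 Quantities of interest

Let $\mathbb P$ and $\mathbb E$ refer to the joint law of the pins and the steady state, and put $\|X\|=(\mathbb E|X|^2)^{1/2}$. This law is invariant under shifts of $z$ and permutations of the lines. We therefore follow line 1 and drop its index.

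The mean velocity is $v=\mathbb E[\mathbf e\cdot\mathbf w_z]$. By (2),

$$\|\mathbf w_z\|^2=Fv,\qquad\|\partial_z(H+\ln\nu)\|^2=F^2-Fv,\tag{6}$$

so $0\le v\le F$. The ratio $v/F$ is the resistivity divided by its free flux-flow value.

Let $g$ be a bounded single-valued function of line 1 and the pins, with bounded gradient. Adding the first identity in (2) to the definition of $v$ and applying Cauchy-Schwarz gives

$$\sqrt{v/F}\le\|\mathbf e+\partial_0g\|+\sum_{z\ne0}\|\partial_zg\|.\tag{7}$$

A *block* of length $j$ consists of the layers $0,\dots,j$, or a translate of them. Its *chord* is the linear interpolation between its end elements. Let $\varphi$ be the displacements of the interior elements from the chord. Let $\tilde\omega$ be the pins of the interior layers, also measured from the chord. These variables remove the tilt of the line, on which we have no uniform bound.

Let $G_j$ be the law of the Gaussian random-walk bridge of $j$ steps. The single-line partition function and Gibbs measure of the block are

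$$Z_j=G_j[e^{-V}],\qquad\mu_j=e^{-V}G_j/Z_j,$$

where $V$ is the pinning energy of the interior elements. Both depend only on $\tilde\omega$. Put $a_j=E_P\ln Z_j$.

We have $1\le Z_j\le e^{Aj}$ and $d\mu_j/dG_j\le e^{Aj}$. Together with (4), this gives

$$\mu_j[|\varphi_1|^2+|\varphi_{j-1}|^2]\le Cj,\qquad\mu_j(|\varphi_z|>t)\le e^{Aj-2t^2/j}.\tag{8}$$

The gradients of $\ln Z_j$ with respect to the two ends are $\mu_j[\varphi_1]$ and $\mu_j[\varphi_{j-1}]$. Thus $\ln Z_j$ is $C\sqrt j$-Lipschitz in the ends.

The *blurred chord* is obtained by adding independent standard Gaussian vectors to the two ends of the chord. Let $\hat\omega$ be the interior pins measured from it. Define

$$D_j=\mathbb E\,\mathrm{KL}\big(\mathcal L(\varphi|\tilde\omega)\,\big|\,\mu_j\big),\qquad I_j=\mathrm{KL}\big(\mathcal L(\hat\omega)\,\big|\,P\big).$$

The first quantity measures the distance from single-line equilibrium. The second measures how atypical the surroundings of the line are.

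Given all other elements, the interiors of non-overlapping sub-blocks are independent under $\mu_j$. Superadditivity therefore gives the first of the inequalities

$$D_j\ge\lfloor j/j'\rfloor D_{j'},\qquad\|\kappa_z\|^2\le C(1+D_2).\tag{9}$$

In the second, $\kappa_z=\mathbf r_{z+1}-2\mathbf r_z+\mathbf r_{z-1}$ is the curvature. That bound follows from (4), because $\kappa_1=-2\varphi_1$ in a block of length 2.

## 4. Disordered vortex matter at weak drive

### 4.1 Current-voltage characteristics

**Theorem.** *There are constants $C,\gamma>0$ such that, for all $N$ and $W$, all $0<F<1$ and all $L\ge\ln(1/F)\ln(LW)$,*

$$\frac vF\le C\left[n^\gamma+\Big(\frac{N^2}{\ln(1/F)}\Big)^\gamma\right].\tag{10}$$

For fixed $N$ it follows that $\limsup_{L\to\infty}v/F$ tends to zero as $F\to0$ and $W\to\infty$, in either order. At positive density it follows that

$$\limsup_{F\to0}\,\limsup_{L\to\infty}\,v/F\le Cn^\gamma,$$

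uniformly in the number of lines. Both $n$ and the flux-flow resistivity are proportional to $B$, so the linear resistivity is $O(B^{1+\gamma})$.

For the proof, set $c_*=(3+A+\max U)^{-1}$ and

$$\ell=\Big\lfloor\min\{W^2/N,\ c_*N^{-2}\ln(1/F)\}^{1/3}\Big\rfloor,\qquad K=N\ell^2,\qquad\ell_0=K\ell.$$

It suffices to show that $v/F\le C\ell^{-c}$. Since $v\le F$, we may assume that $\ell$ exceeds any required constant. The definitions imply

$$\ell_0\le W^2,\qquad N\ell_0\le c_*\ln(1/F),\qquad\ell_0\ln(LW)\le L.\tag{11}$$

We first show that the line is locally close to equilibrium in a typical environment. We then deduce that it is localized, and use this to construct $g$ in (7).

### 4.2 Local equilibrium in a typical environment

Take a block of length $2\le j\le\ell_0$. Let $\lambda$ be the conditional law of its interior, given the pins and all other elements of all lines. Let $\mathcal U\ge0$ be the interaction energy of this interior with the other lines, and put $\mu^U=e^{-V-\mathcal U}G_j/Z^U$.

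By (6), the mean Fisher information of $\lambda$ relative to $\mu^U$ is at most $jF^2$. The Gaussian measure $G_j$ has logarithmic Sobolev constant at most $j^2$. A bounded perturbation multiplies this constant by at most the exponential of its oscillation [15]. Hence, by (11),

$$\mathbb E\,\mathrm{KL}(\lambda|\mu^U)\le j^3e^{j(A+N\max U)}F^2\le1.\tag{12}$$

In particular, $D_j\le1+jN\max U$.

**Lemma 1.** *For $2\le j\le\ell_0$, one has $I_j\le C\ln[j(2+D_2)]$.*

*Proof.* Place $\mathbf r_0$ in the fundamental square and let $M=\lfloor(L-1)/j\rfloor$. For $0\le i\le M$, let $S_i$ be the position of the element in layer $ij$ plus an independent standard Gaussian vector $\xi_i$. The mutual information of $\omega$ and $S$ is at most $h(S)-h(\xi)$, where $h$ denotes differential entropy.

Pass to the variables $S_0$, $S_1-S_0$ and the second differences of $S$. This change has unit Jacobian. Each second difference has norm at most $j^2\|\kappa_z\|+C$. The bonds of the closed line sum to zero, and any two differ by a sum of at most $L$ curvatures, so $\|S_1-S_0\|\le L^2\|\kappa_z\|+C$.

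Bounding each entropy by that of a Gaussian and using (9), we obtain

$$\mathbb E\,\mathrm{KL}(\mathcal L(\omega|S)|P)\le CM\ln[j(2+D_2)]+C\ln(LW).$$

Given $S$, shifting the layers to the blurred chords preserves $P$. By superadditivity, the left side is therefore at least $MI_j$. Divide by $M$ and use (11). ∎

The next step removes the interaction, with constants independent of $N$.

**Lemma 2.** *For every block of length $2\le j\le\ell$,*

$$D_j\le Cj\ell^{-2/5},\qquad I_j\le C\ln j,\qquad\|\varphi_z\|\le Cj.\tag{13}$$

*Proof.* Divide a block of length $\ell_0$ into $K$ sub-blocks of length $\ell$, and consider the free energy

$$\Psi=\mathbb E\big\{\mathrm{KL}(\lambda|G_{\ell_0})+\lambda[V+\mathcal U]\big\}.$$

For a lower bound, condition on the junctions between sub-blocks, apply superadditivity and discard $\mathcal U$. For an upper bound, use (12). This gives

$$K(D_\ell-\mathbb E\ln Z_\ell-A)\le\Psi\le1-\mathbb E\ln Z^U.\tag{14}$$

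By the Gibbs variational principle, $-\ln Z^U$ is at most the free energy of any trial measure. Choose $\mathbf y$ uniformly in a centered square of area $\ell_0$, which fits into the torus by (11). Place the junctions on the blurred chord of the long block, each shifted by $\mathbf y$ and by its own independent standard Gaussian vector. Fill each sub-block with its single-line Gibbs measure. Averaged over $\mathbf y$ and the blur, the trial free energy has three contributions.

*Junctions.* Under $G_{\ell_0}$ the junctions form a bridge with step variance $\ell$. The trial steps have bounded mean square, except for the first and last, whose mean square is $O(\ell_0)$. The relative entropy is thus at most $CK\ln\ell+C\ell_0/\ell\le CK\ln\ell$. The pinning energy of the junctions is nonpositive.

*Sub-blocks.* Each contributes $-\ln Z_\ell$. Given $\mathbf y$ and the junction noises, the environments of the inner $K-2$ sub-blocks are fixed shifts of $\hat\omega$. Lemma 1 and $D_2\le CN$ give $I_{\ell_0}\le CK$. Apply (5) with layers as coordinates and $d_i=A$. The mean sum of the $\ln Z_\ell$ is then at least $(K-2)a_\ell-CK\sqrt\ell$. The two outer sub-blocks have $\ln Z_\ell\ge0$, and $2a_\ell\le CK$.

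*Repulsion.* The outer sub-blocks contribute at most $2\ell N\max U\le CK$. Consider an element of an inner sub-block and a fixed element of another line. By the tail bound in (8), their mean interaction integrates over $\mathbf y$ to at most $C\ell^2$. The average contribution per layer is therefore at most $CN\ell^2/\ell_0=C/\ell$, and the total is at most $CK$.

Altogether, $-\mathbb E\ln Z^U\le K(-a_\ell+C\sqrt\ell)$.

On the other side of (14), the Lipschitz bound and (5) give $\mathbb E\ln Z_\ell\le a_\ell+C\sqrt{\ell(1+I_\ell)}$. Using Lemma 1 and $D_2\le D_\ell<\infty$, we find

$$D_\ell\le C\sqrt{\ell\ln[\ell(2+D_\ell)]}.$$

Hence $D_\ell\le C\ell^{3/5}$. The three claims now follow from (9), Lemma 1 and (4), respectively. ∎

### 4.3 Annealed environments are rare

The annealed law of the pins in a block of length $k$ is $P^*=Z_kP/E_PZ_k$. Put $a_k^*=E_{P^*}\ln Z_k$. The next lemma is where two transverse dimensions are essential.

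**Lemma 3.** *There is a constant $0<c_0\le1$ such that $a_k^*\ge a_k+c_0k$ for all sufficiently large $k$ and $W$.*

*Proof.* Since $a_k^*=\ln E_PZ_k+\mathrm{KL}(P^*|P)\ge a_k+\mathrm{KL}(P^*|P)$, it suffices to bound this relative entropy from below.

Let $\Lambda=E_Pe^{-V_z(0)}$. To sample $P^*$, first draw $\varphi$ from $G_k$. Then draw the layers independently, with densities $e^{-V_z(\varphi_z)}/\Lambda$ relative to $P$.

Fix a large integer $s$, take $k\ge2s$, and let $M=\lfloor k/s\rfloor$. For $0\le i<M$ put $Y_i=\varphi_{is}+\sqrt s\,\xi_i$, with independent standard Gaussians $\xi_i$. Both $Y_0$ and the increments of $Y$ have variance at most $3s$ per component. The mutual information of the pins and $Y$ is therefore at most $h(Y)-h(\sqrt s\,\xi)\le M\ln3$. Superadditivity gives

$$\mathrm{KL}(P^*|P)\ge\sum_i\mathrm{KL}(P_i^*|P)-M\ln3,\tag{15}$$

where $P_i^*$ is the law of the layers $is<z<(i+1)s$, seen from $Y_i$.

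In these layers define $\sigma_{z\mathbf q}=e^{-V_z(Y_i+\mathbf q)}/\Lambda-1$ for $\mathbf q\in3b\mathbb Z^2$. With $d=z'-z$, set

$$\mathcal Q=\sum_{z<z'}\frac1d\sum_{|\mathbf q|\le\sqrt s}\ \sum_{|\mathbf q'-\mathbf q|\le\sqrt d}\sigma_{z\mathbf q}\sigma_{z'\mathbf q'}.$$

Under $P$, and for large $W$, the variables in this sum are independent, centered and bounded. The coefficient matrix has zero diagonal, and its squared entries sum to at most $Cs^2\ln s$. Its row and column sums, and hence its operator norm, are at most $Cs$.

For such variables and a zero-diagonal matrix $J$, the Hanson-Wright estimate [16] bounds the logarithmic generating function by $Ct^2\sum J^2$ whenever $0\le t\le c/\|J\|_{\rm op}$. Thus

$$\ln E_Pe^{t\mathcal Q}\le Ct^2s^2\ln s\qquad(0\le t\le c/s).$$

Under the annealed law, put $X_z=\varphi_z-Y_i$. Given $\varphi$ and $Y$, the layers are independent, and $\sigma_{z\mathbf q}$ has mean $\psi(\mathbf q-X_z)$, where

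$$\psi(\mathbf r)=\Lambda^{-2}\,\mathrm{Cov}_P\big(e^{-V_z(\mathbf r)},e^{-V_z(0)}\big).$$

This function is continuous and positive at the origin. It is nonnegative everywhere, because increasing functions of a Poisson process are positively correlated [17].

The Gaussian increment $X_{z'}-X_z$ has variance between $d/2$ and $d$ per component. Given an increment of size $O(\sqrt d)$, the vector $X_z$ has mean $O(\sqrt s)$ and variance between $s$ and $2s$. The density of $(X_z,X_{z'})$ is therefore at least $c/(sd)$ within unit distance of each pair $(\mathbf q,\mathbf q')$ in the sum.

There are at least $csd$ such pairs for each $z<z'$. Hence $E_{P_i^*}\mathcal Q\ge c\sum_{z<z'}d^{-1}\ge cs\ln s$.

Apply (3) to $t\mathcal Q$, with $ts$ a sufficiently small constant. This yields $\mathrm{KL}(P_i^*|P)\ge c\ln s$. Fix $s$ so that this exceeds $1+\ln3$. Then (15) proves the claim with $c_0=1/(2s)$. ∎

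Let $\mathcal E$ be the steady-state event that the block $[0,k]$ has $\ln Z_k\ge a_k+c_0k/2$. Put $c_1=c_0^2/(80A^2)$.

**Lemma 4.** *If $k$ is large and $e^{c_1k}\le\ell$, then $\mathbb P(\mathcal E)\le Ce^{-c_1k/2}$.*

*Proof.* A block of length $j=\lfloor e^{c_1k}\rfloor$ contains $\lfloor j/k\rfloor$ consecutive sub-blocks of length $k$. For each of them, consider all choices of ends at integer offsets of size at most $j^2+1$ from the blurred chord of the long block. Call the sub-block *deep* if some such choice gives $\ln Z_k\ge a_k+c_0k/4$.

The number $n_{\rm d}$ of deep sub-blocks depends only on $\hat\omega$. Under $P$ the sub-blocks are independent. By (5) and a union bound, each is deep with probability at most $Cj^8e^{-c_0^2k/(8A^2)}\le Cj^{-2}$. Thus $E_Pj^{n_{\rm d}}\le C$, and (3) and (13) give

$$\mathbb E\,n_{\rm d}\le(I_j+C)/\ln j\le C.$$

By (13), the actual ends of a sub-block lie within $j^2$ of the blurred chord, except with probability $Cj^{-2}$. Rounding their offsets changes $\ln Z_k$ by at most $C\sqrt k\le c_0k/4$. Consequently $\lfloor j/k\rfloor\,\mathbb P(\mathcal E)\le\mathbb E\,n_{\rm d}+C/j\le C$. ∎

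### 4.4 Localization of the driven line

From now on, let

$$m_1=\lfloor\ell^{1/10}\rfloor,\qquad\delta=m_1^{-1/8},\qquad k=\Big\lfloor\frac{\ln(1/\delta)}{24A}\Big\rfloor.$$

Lemmas 3 and 4 apply to this $k$, and (13) gives

$$D_j\le Cm_1^{-3}\qquad(j\le5m_1).\tag{16}$$

For $m_1\le m\le2m_1$, consider the block $[-m,m]$. We call the layers $0<z<k$ its *window*. Split the pins of the block as $\tilde\omega=(\omega',\omega'')$, where $\omega'$ are those in the window.

**Lemma 5.** $\ \mathbb E\,\mathrm{KL}(\mathcal L(\omega'|\omega'')|P)\le Ak+C$.

*Proof.* Place $M\ge c\ell^{9/10}$ disjoint translates of $[-m,m]$ strictly inside a block of length $\ell$. Measure its pins and interior elements from the blurred chord, obtaining $(\hat\omega,\hat\varphi)$.

Define a reference law $R$ as follows. Draw $\hat\omega$ from $P$. Then draw $\hat\varphi$ from the Gibbs measure $\hat\mu$ whose ends are those of the blurred chord and whose potential is switched off in all $M$ windows. The chain rule, with additional conditioning on the blur, gives

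$$\mathrm{KL}(\mathcal L(\hat\omega,\hat\varphi)|R)\le I_\ell+D_\ell+\mathbb E\ln(d\mu_\ell/d\hat\mu).$$

The last term has three parts. Blurring changes the bridge energy by a term linear in the blur, which has mean zero, plus a quadratic term of bounded mean. It changes $\ln Z_\ell$ by at most $C\sqrt\ell$ on average. Switching off the windows contributes at most $MAk$. By (13), the total is at most $C\ell^{3/5}+MAk$.

Under $R$, the pins of the windows are independent Poisson processes, conditionally on the elements and all remaining pins. This stays true when each window is shifted to the chord of its own sub-block. By superadditivity and stationarity, the total relative entropy is at least $M$ times the quantity in the lemma. ∎

Let $\chi$ be the standard Gaussian density on $\mathbb R$, and let $x_0=\mathbf e\cdot\mathbf r_0$. Write $\mu$ for the Gibbs measure of $[-m,m]$, and define

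$$p_m(x)=\mu[\chi(x-x_0')],$$

where $x_0'$ is the coordinate of the resampled middle element. This probability density depends only on the pins and on $\mathbf r_{\pm m}$. We now show that the actual element is rarely found where $p_m$ is small.

**Lemma 6.** *For $m_1\le m\le2m_1$, one has $\mathbb P(p_m(x_0)<\delta)\le C\delta^c$.*

*Proof.* Define $\mu^\circ$ and $p^\circ$ like $\mu$ and $p_m$, but with the potential switched off in the window. Then $p^\circ\le e^{Ak}p_m$. Consider the event

$$\mathcal B=\{p^\circ(x_0)\le e^{Ak}\delta,\quad|\varphi_k-\varphi_0|\le\delta^{-1/2},\quad|\varphi_0|\le m^2\}.$$

It is determined by $\omega''$, $\varphi_0$ and $\varphi_k$.

Join $[0,k]$ to $[-m,m]$ by $O(\ln m)$ nested blocks, each at most twice as long as the previous one. By (13), successive chord slopes differ by at most $C$ in norm. Hence $\|\varphi_k-\varphi_0\|\le Ck\ln m$, and Chebyshev's inequality gives

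$$\mathbb P(p_m(x_0)<\delta)\le\mathbb P(\mathcal B)+C\delta(k\ln m)^2+Cm^{-2}.\tag{17}$$

On $\mathcal B$, every element of the window is spread out under $\mu^\circ$. To see this, let $\mathcal I$ be a unit interval. If it contains a point at which $p^\circ\le e^{Ak}\delta$, then $\mu^\circ(x_0\in\mathcal I)\le e^{Ak}\delta/\chi(1)$. In all cases, therefore, $\mu^\circ(\mathcal B,\,x_0\in\mathcal I)\le Ce^{Ak}\delta$.

Tile the torus with square cells $q$ of side between 1 and 2, and let $q^+$ be the $b$-neighborhood of $q$. Under $\mu^\circ$, the window elements satisfy

$$\varphi_z=\varphi_0+(z/k)(\varphi_k-\varphi_0)+\beta_z,$$

where $\beta$ is an independent Gaussian bridge. Fix $\beta$. On $\mathcal B$, the condition $\varphi_z\in q^+$ (modulo $W$) confines $x_0$ to intervals of length $C\delta^{-1/2}$, spaced $W$ apart. At most two of them are compatible with $|\varphi_0|\le m^2$, because $W\ge\ell^{3/2}$. It follows that

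$$t_{zq}:=\mu^\circ(\mathcal B,\,\varphi_z\in q^+)\le Ce^{Ak}\delta^{1/2},\qquad\sum_qt_{zq}\le C.\tag{18}$$

Now let $Z_k$ be the partition function of $[0,k]$, and put

$$f=\ln Z_k-a_k^*,\qquad\mathcal N=\mu^\circ[1_{\mathcal B}Z_kf].$$

Then $|f|\le Ak$ and $\mu[1_{\mathcal B}f]=\mathcal N/\mu^\circ[Z_k]$, where the denominator is at least one.

Fix $\omega''$. If $\omega'$ has law $P$, then $\mathcal N$ has mean zero, by the definition of $a_k^*$ and the shift invariance of $P$.

Changing the pins in cell $q$ of layer $z$ changes $Z_k$ by at most $e^{Ak}$ times the bridge probability of being in $q^+$ in that layer. Moreover, $|\partial(Z_kf)/\partial Z_k|\le1+Ak$. So $\mathcal N$ changes by at most $(1+Ak)e^{Ak}t_{zq}$. By (18), the squares of these bounds sum to at most $Ce^{4Ak}\delta^{1/2}$. Inequality (5), applied conditionally on $\omega''$, and Lemma 5 give

$$\mathbb E|\mathcal N|\le Ce^{3Ak}\delta^{1/4}\le C\delta^{1/8}.$$

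Pinsker's inequality and (16) transfer this estimate from $\mu$ to the steady state:

$$|\mathbb E[1_{\mathcal B}f]|\le C\delta^{1/8}+Ckm_1^{-3/2}.$$

Outside $\mathcal E$, however, Lemma 3 gives $f\le-c_0k/2$. Therefore

$$\mathbb P(\mathcal B)\le C\big[\mathbb P(\mathcal E)+\delta^{1/8}+m_1^{-3/2}\big].$$

Lemma 4 and (17) complete the proof. ∎

### 4.5 From localization to the velocity

We first choose $m$ so that $p_m$ responds weakly to the ends of its block. Let $\bar{\mathbb E}$ denote the average after resampling the block $[-2m_1-1,\,2m_1+1]$ from its single-line Gibbs measure. Let $\mathcal F_m$ be generated by the pins and by all elements of line 1 except those with $|z|<m$.

Then $p_m=\bar{\mathbb E}[\chi(\cdot-x_0)|\mathcal F_m]$ is a reverse martingale in $L^2(dx)$. Denote the norm of this space by $|\cdot|_2$, and put $\Delta_m=|p_{m-1}-p_m|_2\le1$. Orthogonality of the increments gives $\sum_m\bar{\mathbb E}\Delta_m^2\le|\chi|_2^2\le1$. We can therefore fix $m\in(m_1,2m_1]$ with $\bar{\mathbb E}\Delta_m^2\le1/m_1$.

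The end $\mathbf r_m$ enters $\mu$ only through its bond to $\mathbf r_{m-1}$. Hence

$$\partial_mp_m=\mathrm{Cov}_\mu\big(\chi(\cdot-x_0),\mathbf r_{m-1}\big)=\bar{\mathbb E}\big[(p_{m-1}-p_m)\,\kappa_m\,\big|\,\mathcal F_m\big].\tag{19}$$

After resampling, the density of $\kappa_m$ is at most $e^A$ times a fixed Gaussian density, so its fourth moment is bounded. By Jensen's inequality and Cauchy-Schwarz,

$$\bar{\mathbb E}|\partial_mp_m|_2^2\le\bar{\mathbb E}\big[\Delta_m^2|\kappa_m|^2\big]\le Cm_1^{-1/2}.$$

The covariance formula in (19) and the bound (8) also give $|\partial_mp_m|_2^2\le Cm_1$ for every configuration. Pinsker's inequality and (16) then allow us to return to the steady state. The other end is treated in the same way, so

$$\mathbb E|\partial_{\pm m}p_m|_2^2\le Cm_1^{-1/2}=C\delta^4.\tag{20}$$

Let $\Theta$ be smooth and nondecreasing, equal to 0 on $[0,1/2]$ and to 1 on $[1,\infty)$. In (7) we take

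$$g=\int_{x_0}^\infty\Theta\big(p_m(x)/\delta\big)\,dx.$$

This function is unchanged when the line is translated by a period. The set $\{p_m>\delta/2\}$ has length at most $2/\delta$, so $0\le g\le2/\delta$.

Only three gradients of $g$ are nonzero. At the middle element, $\partial_0g=-\mathbf e\,\Theta(p_m(x_0)/\delta)$, and Lemma 6 gives

$$\|\mathbf e+\partial_0g\|^2\le\mathbb P(p_m(x_0)<\delta)\le C\delta^c.$$

At the ends, Cauchy-Schwarz on $\{p_m>\delta/2\}$ gives $|\partial_{\pm m}g|\le C\delta^{-3/2}|\partial_{\pm m}p_m|_2$. By (20), $\|\partial_{\pm m}g\|^2\le C\delta$.

Inequality (7) now yields $v/F\le C\delta^c$. Since $\delta\le C\ell^{-1/80}$, this proves the theorem. ∎

## 5. Conclusion

We have bounded the steady-state velocity of interacting vortex lines directly from their Langevin equations. The suppression of flux flow that was observed in Ref. [2] for one system size and temperature persists for infinitely long lines. At sufficiently small drive and density, it occurs at every positive temperature and every pinning strength. For finitely many lines in an unbounded sample, the current-voltage curve has zero slope at the origin.

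The logarithmic factor in (10) is much weaker than the predicted creep law, which we have not proved. The constants are not optimized and are not suited to a numerical comparison with YBCO. At positive density, the bound takes $F\to0$ before $N\to\infty$, and it does not decide whether the linear resistivity vanishes exactly at a fixed nonzero field.

## References

[1] G. Blatter et al., Rev. Mod. Phys. **66**, 1125 (1994); D. S. Fisher, M. P. A. Fisher and D. A. Huse, Phys. Rev. B **43**, 130 (1991).

[2] H. Assi, H. Chaturvedi, U. Dobramysl, M. Pleimling and U. C. Täuber, arXiv:1509.02227.

[3] M.-B. Luo and X. Hu, arXiv:cond-mat/0612051; H. Chaturvedi, U. Dobramysl, M. Pleimling and U. C. Täuber, arXiv:1907.05804; F. Elías, A. B. Kolton and K. J. Wiese, arXiv:2204.09003.

[4] G. Russo, E. E. Ferrero, A. B. Kolton, A. Rosso and D. Vandembroucq, arXiv:2604.17600.

[5] M. V. Feigel'man, V. B. Geshkenbein, A. I. Larkin and V. M. Vinokur, Phys. Rev. Lett. **63**, 2303 (1989); P. Chauve, T. Giamarchi and P. Le Doussal, Phys. Rev. B **62**, 6241 (2000).

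[6] N. Dirr, P. W. Dondl and M. Scheutzow, arXiv:0911.4254.

[7] Y. Bakhtin and H.-B. Chen, arXiv:2101.05653.

[8] A. A. Middleton, Phys. Rev. Lett. **68**, 670 (1992).

[9] M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Commun. Math. Phys. **118**, 31 (1988).

[10] H. Spohn, J. Stat. Phys. **71**, 1081 (1993); A. Dechant and S. Sasa, Phys. Rev. E **97**, 062101 (2018).

[11] H. Lacoin, arXiv:0901.0699; see also Q. Berger and H. Lacoin, arXiv:1506.09055.

[12] E. Bates and S. Chatterjee, Ann. Probab. **48**, 2755 (2020); *Full-path overlap for directed polymers in strong disorder*, arXiv:2612.47175; see also S. Chatterjee, arXiv:1806.04220.

[13] V. I. Bogachev, N. V. Krylov, M. Röckner and S. V. Shaposhnikov, *Fokker-Planck-Kolmogorov Equations* (AMS, 2015).

[14] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities* (Oxford, 2013).

[15] R. Holley and D. Stroock, J. Stat. Phys. **46**, 1159 (1987).

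[16] M. Rudelson and R. Vershynin, Electron. Commun. Probab. **18**, no. 82 (2013), proof of Theorem 1.1.

[17] G. Last and M. Penrose, *Lectures on the Poisson Process* (Cambridge, 2017), Harris-FKG inequality.
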